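\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\fp}{\mathbb{F}_p}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\MU}{\mathit{MU}}
\newcommand{\BP}{\mathit{BP}}
\newcommand{\CP}{\mathbb{C}P^{\infty}}
\newcommand{\Einf}{\mathcal{E}_{\infty}}
\newcommand{\ev}{\mathrm{ev}}

\title[$\BP$ is not $H_\infty$]{The Brown--Peterson spectrum is not $H_\infty$: a comparison and its applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Lawson and Senger proved that the Brown--Peterson spectrum $\BP$ is not an $\Einf$--ring spectrum. Their obstructions are secondary operations, and they leave open whether $\BP$ has an $H_\infty$--structure. We show that it has none, at any prime. We compare an even $H_\infty$--ring spectrum with $\MU$ through their smash product and then pass to indecomposables.

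The comparison restricts the degrees of the generators of every connective $H_\infty$--ring spectrum with even homotopy. It also rules out finite wedges of nonnegative even suspensions of $\BP$, and it shows that the $H_\infty$ axioms can be satisfied on $\BP$ through arity $m$ exactly when $m<p^2$.
\end{abstract}
\maketitle

\section{Introduction}
In \cite{Law18} Lawson answered a question of May \cite{May75} by showing that $\BP$ has no $\Einf$--structure at the prime $2$, and Senger \cite{Sen17} did the same at odd primes. Both proofs use secondary Dyer--Lashof operations, whose construction requires coherent homotopies. An $H_\infty$--structure \cite{BMMS86} consists only of maps $D_jR\to R$ out of the extended powers which satisfy identities in the homotopy category, and it need not come from an $\Einf$--structure \cite{Noe14b}. So these theorems do not decide whether $\BP$ is an $H_\infty$--ring spectrum.

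Work on that question goes back to McClure \cite[\S VIII.7]{BMMS86}, and the results known to us all assume some compatibility with $\MU$. Hu, Kriz and May \cite{HKM01} ruled out a structured map $\BP\to\MU_{(p)}$. Johnson and Noel \cite{JoN10} showed for $p\leq 13$ that Quillen's map $\MU_{(p)}\to\BP$ cannot be $H_\infty$, and Sukarto \cite{Suk26} recently proved this for all $p$. We will assume no compatibility at all.

Our strategy resembles that of \cite[\S 4]{Noe14a}. There Noel, adapting an argument of French, shows that the spectral sequence relating $H_\infty$--maps to $\Einf$--maps can be computed from resolutions that are only flat. He compares two resolutions through a biresolution, so that no map between them is needed. For polynomial algebras he then calculates with indecomposables, regarded as modules over the operations \cite[\S 3.4]{Noe14a}. By analogy, one can view $\MU$ and a hypothetical $H_\infty$ form of $\BP$ as two flat resolutions of the sphere, with $\MU\wedge\BP$ as the biresolution. We prove the comparison we need directly.

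The main result is Theorem \ref{thm:gap}. It says that if a connective $H_\infty$--ring spectrum with even homotopy has no indecomposables in the degrees $d$ with
\[ |v_h|<d\leq 2|v_h|, \]
for some $h\geq 2$, then $v_{h+2}$ is decomposable. Section \ref{sec:comparisons} deduces this from two calculations, which are carried out in Section \ref{sec:calculations}. Section \ref{sec:applications} draws the following consequences at every prime.
\begin{enumerate}
\item If $R$ is such a ring spectrum and $\pi_*R/p$ is finitely generated as an algebra over $\fp[v_1,v_2,\dots]$, then it is finitely generated over $\fp$ (Theorem \ref{thm:fg}).
\item Neither $\BP$ nor its $p$--completion has an $H_\infty$--structure (Theorem \ref{thm:bp}).
\item The same holds for every nonzero finite wedge of nonnegative even suspensions of $\BP$ (Theorem \ref{thm:bp}).
\item The $H_\infty$ axioms can be satisfied on $\BP$ through arity $m$ if and only if $m<p^2$ (Theorem \ref{thm:arity}).
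\end{enumerate}
To our knowledge (1) and (3) are new even for $\Einf$--structures.

\section{Comparisons}\label{sec:comparisons}
\subsection{Power operations on indecomposables}
Fix a prime $p$. We call a spectrum \emph{even} if it is connective and its odd homotopy groups vanish. A class in $\pi_{2n}$, or a cohomology class of degree $-2n$, has \emph{weight} $n$. An even homotopy commutative ring spectrum is complex orientable. Given an orientation, we write $F$ for the formal group law, $[p](x)=x\langle p\rangle(x)$ for the $p$--series, and $v_j$ for the coefficient of $x^{p^j}$ in $[p](x)$. Our reference for complex orientations and $\MU_*$ is \cite[Part II]{Ada74}.

Let $R$ be either the sphere or an even $H_\infty$--ring spectrum, so that $S=\MU\wedge R$ is even. We orient $S$ using $\MU$. Fix a surjection from $\pi_0R=\pi_0S$ to a field $k$ of characteristic $p$, and let $\fm$ be the kernel of $S_*\to\pi_0S\to k$. We write $N_n(S)$ for the part of $\fm/\fm^2$ of weight $n$ and call
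\[ N(S)=\bigoplus_{n>0}N_n(S) \]
the \emph{indecomposables} of $S$. When $R$ is even we define $N(R)$ in the same way.

The periodic Thom spectrum $\bigvee_{n\in\bZ}\Sigma^{2n}\MU$ is $H_\infty$, and hence so is its smash product with $R$. For each space $Z$ this gives a cyclic power operation
\[ P\colon S^{2n}(Z)\to S^{2pn}(Z\times BC_p), \]
natural in $Z$ and for $H_\infty$--maps of $R$. Let $\alpha\in S^2(BC_p)$ be the Euler class of the standard character. We use the following standard properties; see \cite[Ch.~I, VIII]{BMMS86} and \cite{Qui71}.
\begin{enumerate}
\item[(P1)] $P(1)=1$, $P(ab)=P(a)P(b)$, and $P(a)$ restricts to $a^p$ on $Z$.
\item[(P2)] $P(a+b)=P(a)+P(b)+C(a,b)\langle p\rangle(\alpha)$, where $C$ is the integral polynomial $C(a,b)=((a+b)^p-a^p-b^p)/p$.
\item[(P3)] If $x$ is the Euler class of a line bundle, then $P(x)=\prod_{i=0}^{p-1}F(x,[i](\alpha))$.
\item[(P4)] If $a\in\pi_{2n}S$, then $P(P(a))\in S^*(BC_p\times BC_p)$ is $GL_2(\fp)$--invariant.
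\end{enumerate}
The reason for (P4) is that $P(P(a))$ is restricted from $B\Sigma_{p^2}$ along the regular representation of $C_p\times C_p$, and $GL_2(\fp)$ acts on this subgroup by conjugation in $\Sigma_{p^2}$.

The next definition is the even part of the Adem relations, written with generating functions as in \cite{BuM82,Ste83}.

\begin{defn}
A \emph{Dyer--Lashof module} is a graded $\fp$--vector space $M=\bigoplus_{n>0}M_n$ with additive maps $Q_i\colon M_n\to M_{pn+i}$ for $i\geq 1$, such that for each homogeneous $a\in M$ the series
\begin{equation}\label{eq:adem}
\sum_{i,l\geq 1}Q_lQ_i(a)\,y^l\,(x^p-xy^{p-1})^i
\end{equation}
is invariant under the linear action of $GL_2(\fp)$ on $x$ and $y$.
\end{defn}

\begin{prop}\label{prop:module}
For $a\in S_*$ of positive weight write $P(a)=\sum_i a_i\alpha^i$. The rule $Q_i(a)=a_i \bmod \fm^2$ makes $N(S)$ a Dyer--Lashof module. This structure is natural for $H_\infty$--maps of $R$ that preserve the chosen maximal ideals.
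\end{prop}
\begin{proof}
Since $S$ is even, the Gysin sequence gives $S^{\ev}(BC_p)=S^*[[\alpha]]/[p](\alpha)$, so $P(a)$ can be written in this form. The coefficients of $\langle p\rangle$ lie in $\fm$, and so do those of any homogeneous power series of positive weight. Hence
\begin{itemize}
\item[$(*)$] reducing coefficients modulo $\fm^2$ kills every multiple of $\langle p\rangle$ of positive weight, in any number of variables.
\end{itemize}
By $(*)$ and (P2), $Q_i$ is well defined and additive. If $a\in\fm$ is homogeneous, possibly of weight zero, then all coefficients of $P(a)$ lie in $\fm$: the constant term is $a^p$ and the others have positive weight. So by (P1) the $Q_i$ vanish on $\fm^2$. Naturality is clear.

It remains to check \eqref{eq:adem}. Write $x$ and $y$ for the Euler classes of the first and second copies of $BC_p$, and put $A=S^*[[x,y]]/([p](x),[p](y))$. Two Gysin sequences give an exact sequence of $S^*[[x,y]]$--modules
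\[ 0\to A\to S^{\ev}(BC_p\times BC_p)\to S^{\mathrm{odd}}(BC_p\times\CP) \]
and identify the last term with a submodule of $S^*[[x,y]]$. For a homogeneous $r\in S^{\ev}(BC_p)$ and any $m$, write $r=\sum_{i<m}r_ix^i+x^mr'$. By (P1) and (P2),
\begin{equation}\label{eq:tail}
P(r)\equiv\sum_{i<m}P(r_i)P(x)^i+P(x)^mP(r') \pmod{\langle p\rangle(y)A}.
\end{equation}
As $x$ divides $P(x)$, the image of $P(r)$ in $S^*[[x,y]]$ is divisible by every power of $x$, and so it is zero. Thus $P(r)\in A$, and likewise $P(r')\in A$.

By $(*)$, reduction of coefficients is a well-defined map from each positive weight part of $A$ to $N(S)[[x,y]]$. It is $GL_2(\fp)$--equivariant because $F$ is additive modulo $\fm$. For the same reason $P(x)\equiv x^p-xy^{p-1}$ modulo $\fm$. Taking $r=P(a)$ and letting $m$ grow in \eqref{eq:tail}, we see that $P(P(a))$ reduces to \eqref{eq:adem}. The terms with $i=0$ or $l=0$ drop out because $p$th powers are decomposable. Now apply (P4).
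\end{proof}

We need just one relation for each power $q$ of $p$. Set
\[ i(q)=(p-1)(q+1),\qquad n(q)=(2p-1)q-1,\qquad l(q)=(p-1)(p^2q-pq+1). \]
For $q>1$ these numbers describe a composite
\[ M_{q-1}\xrightarrow{\ Q_{i(q)}\ }M_{n(q)}\xrightarrow{\ Q_{l(q)}\ }M_{p^3q-1}. \]

\begin{prop}\label{prop:relation}
Let $M$ be a Dyer--Lashof module, $q>1$ a power of $p$, and $e\in M_{q-1}$. Suppose that $Q_ie=0$ whenever $p\leq i\leq pq+p-2$ and $i\neq i(q)$. Then $Q_{l(q)}Q_{i(q)}e=0$.
\end{prop}
\begin{proof}
Let $f(x,y)$ be the part of \eqref{eq:adem}, for $a=e$, of total degree
\[ d=p\,i(q)+l(q)=(p-1)(p^2q+p+1). \]
Put $f_i=Q_{d-pi}Q_ie$ and $\Delta=x^py-xy^p$. Then
\[ f(x,y)=\sum_{0<i<d/p} f_i\,\Delta^i\,y^{d-(p+1)i}. \]
Invariance under the scalings of $x$ shows that $f_i=0$ for $i<p-1$. Both $f$ and $\Delta$ are invariant under $y\mapsto y+x$, so setting $y=1$ gives
\[ \sum_i f_i\,(x^p-x)^i\left((1+x)^{d-(p+1)i}-1\right)=0. \]
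We compute the order in $x$ of the series that multiplies each $f_i$.
\begin{itemize}
\item For $i=p-1$ the exponent of $1+x$ is $(p-1)p^2q$, so the order is $p^2q+p-1$.
\item For $i=i(q)$ the exponent is $(p-1)(p^2-p-1)q$, so the order is exactly $i(q)+q=pq+p-1$.
\item For $i\geq pq+p-1$ the order is at least $i+1\geq pq+p$.
\end{itemize}
All other $f_i$ vanish. The coefficient of $x^{pq+p-1}$ therefore gives $f_{i(q)}=0$.
\end{proof}

\subsection{Complex cobordism}
If $R$ is even with orientation $t$, then $S_*=R_*[b_1,b_2,\dots]$. Here the orientation coming from $\MU$ is
\[ b(t)=t+b_1t^2+b_2t^3+\cdots. \]
In particular $N_n(\MU\wedge Hk)$ is the $k$--line spanned by $b_n$.

Each $N_n(\MU)$ is an $\fp$--line, spanned by the coefficients of $F$ of weight $n$. If $n=p^j-1$, it is generated by $v_j$. If $n+1$ is not a power of $p$, the Hurewicz map carries it isomorphically onto $\fp b_n\subset N_n(\MU\wedge Hk)$.

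The following two calculations are proved in Section \ref{sec:calculations}. Up to normalization the first is due to Kochman \cite{Koc73}.

\begin{prop}\label{prop:kochman}
In $N(\MU\wedge Hk)$ we have $Q_ib_n=0$ unless $p-1$ divides $i$, and for $s\geq 0$
\[ Q_{(p-1)(s+1)}b_n=-\binom{n+s}{n}b_{pn+(p-1)(s+1)}. \]
\end{prop}

\begin{prop}\label{prop:mu}
For every power $q\geq 1$ of $p$, the operation
\[ Q_{l(q)}\colon N_{n(q)}(\MU)\to N_{p^3q-1}(\MU) \]
is an isomorphism.
\end{prop}

\subsection{Comparing $R$ with $\MU$}
Now let $R$ be even. The map $R\to Hk$ is an $H_\infty$--map, because a map from the connective spectrum $D_jR$ to $Hk$ is determined on $\pi_0D_jR$, which is a quotient of $(\pi_0R)^{\otimes j}$. The unit of $R$ is also an $H_\infty$--map. So Proposition \ref{prop:module} gives maps of Dyer--Lashof modules
\[ N(\MU)\xrightarrow{\ \eta\ }N(S)\xrightarrow{\ \epsilon\ }N(\MU\wedge Hk), \]
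whose composite is the Hurewicz map.

\begin{prop}\label{prop:compare}\
\begin{enumerate}
\item The sequence $0\to N(R)\to N(S)\xrightarrow{\epsilon}N(\MU\wedge Hk)\to 0$ is exact.
\item For $j\geq 1$, the classes $v_j\in N(\MU)$ and $v_j\in N(R)$ have the same image in $N(S)$.
\end{enumerate}
\end{prop}
\begin{proof}
The first claim follows from $S_*=R_*[b_1,b_2,\dots]$. For the second, the two $p$--series over $S_*$ are conjugate by $b(t)$. Both have coefficients in $\fm$, and $b(t)\equiv t$ modulo $\fm$. So they agree modulo $\fm^2$.
\end{proof}

\begin{remark}
This is the counterpart of the biresolution in \cite[\S 4]{Noe14a}. Suppose that $k=\fp$ and that every $v_j$ is nonzero in $N(R)$, so that $\eta$ is injective. The complex of Dyer--Lashof modules $[N(\MU)\oplus N(R)\to N(S)]$ then maps onto both
\[ [N(\MU)\to N(\MU\wedge H\fp)]\qquad\text{and}\qquad[N(R)\to N(S)/N(\MU)] \]
with acyclic kernel. The left complex does not depend on $R$. For $R=\BP$ the right one has zero differential, so the left one would be quasi-isomorphic to its homology. The next proof finds the obstruction to this.
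\end{remark}

\begin{thm}\label{thm:gap}
Let $R$ be an even $H_\infty$--ring spectrum, let $k$ be a residue field of $\pi_0R$ of characteristic $p$, and let $h\geq 2$. If $N_n(R)=0$ for all $n$ with
\[ p^h-1<n\leq 2(p^h-1), \]
then $v_{h+2}=0$ in $N(R)$.
\end{thm}
\begin{proof}
Put $q=p^{h-1}$ and $e=b_{q-1}\in N_{q-1}(S)$. Let $p\leq i\leq pq+p-2$. The weight $p(q-1)+i$ of $Q_ie$ lies between $pq$ and $2(pq-1)$. By the hypothesis and Proposition \ref{prop:compare}(1), $\epsilon$ is injective in these weights, so $Q_ie$ is determined by Proposition \ref{prop:kochman}.

By Lucas' theorem, $\binom{q-1+s}{q-1}$ is $1$ modulo $p$ if $q$ divides $s$, and is $0$ otherwise. Our range for $i=(p-1)(s+1)$ amounts to $0<(p-1)s<pq$, and the only multiple of $q$ in this range is $s=q$. Thus $Q_ie=0$ for $i\neq i(q)$, while
\[ \epsilon(Q_{i(q)}e)=-b_{n(q)}. \]

Since $n(q)+1=(2p-1)q$ is not a power of $p$, some generator $z$ of $N_{n(q)}(\MU)$ has Hurewicz image $-b_{n(q)}$. Injectivity of $\epsilon$ gives $Q_{i(q)}e=\eta(z)$. By Proposition \ref{prop:relation},
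\[ \eta(Q_{l(q)}z)=Q_{l(q)}Q_{i(q)}e=0. \]
By Proposition \ref{prop:mu}, $Q_{l(q)}z$ is a nonzero multiple of $v_{h+2}\in N(\MU)$. So $\eta(v_{h+2})=0$, and Proposition \ref{prop:compare} shows that $v_{h+2}=0$ in $N(R)$.
\end{proof}

\section{Applications}\label{sec:applications}
\subsection{Finite generation}
The windows in Theorem \ref{thm:gap} contain none of the weights $p^j-1$, because $2(p^h-1)<p^{h+1}-1$. So if the $v_j$ are all indecomposable, infinitely many other generators must be present.

\begin{thm}\label{thm:fg}
Let $R$ be an even $H_\infty$--ring spectrum. If the ring $\pi_*R/p$ is generated by $v_1,v_2,\dots$ and finitely many other elements, then it is a finitely generated $\fp$--algebra.
\end{thm}
\begin{proof}
Put $B=\pi_*R/p$, and let $B_+$ be its ideal of elements of positive weight. Let $J_n$ be the $B_0$--module $(B_+/B_+^2)_n$. For each residue field $k$ of $B_0$ we have $N_n(R)=J_n\otimes_{B_0}k$.

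We may take the extra generators to be homogeneous of weight at most $n_0$. For $n>n_0$ the module $J_n$ is zero unless $n=p^j-1$, in which case it is generated by $v_j$. So Theorem \ref{thm:gap} applies, at every maximal ideal of $B_0$, to every $h\geq 2$ with $p^h-1\geq n_0$. The cyclic module $J_{p^{h+2}-1}$ therefore vanishes modulo every maximal ideal, and so it is zero. Hence $J_n=0$ for all large $n$, and finitely many of the given generators suffice.
\end{proof}

\subsection{The Brown--Peterson spectrum}
Theorem \ref{thm:gap} with $h=2$ already shows that the usual multiplication on $\BP$ does not extend to an $H_\infty$--structure. The same is true for the Postnikov section $\tau_{\leq 2(p^4-1)}\BP$. The next statement allows any multiplication.

\begin{thm}\label{thm:bp}
At every prime, neither $\BP$ nor $\BP^\wedge_p$ admits an $H_\infty$--ring structure. More generally, let $X$ be either of these spectra, let $r\geq 1$, and let $d_1,\dots,d_r\geq 0$. Then $\bigvee_{i=1}^r\Sigma^{2d_i}X$ admits no $H_\infty$--ring structure.
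\end{thm}
\begin{proof}
Suppose that $R$ is an $H_\infty$--ring spectrum with this underlying spectrum. Write $I_n=(p,v_1,\dots,v_{n-1})$ for $n\leq\infty$. For any complex oriented ring spectrum $E$, the two formal group laws over $\MU_*E=E_*[b_1,b_2,\dots]$ are strictly isomorphic. They therefore define the same ideals $I_n$, and the same $v_n$ modulo $I_n$.

Apply this first to $E=X$ with its usual multiplication. It shows that the sequence $p,v_1,v_2,\dots$ in $\MU_*$ is regular on $\MU_*R=\bigoplus_i\Sigma^{2d_i}\MU_*X$, with quotient $\bigoplus_i\Sigma^{2d_i}\fp[b_1,b_2,\dots]$.

Now apply it to $E=R$ with the given multiplication. We find that $p,v_1,v_2,\dots$ is a regular sequence in $R_*$. Comparing Poincar\'e series shows that $R_*/I_\infty$ has dimension $r$ over $\fp$. So $R_*/p$ is generated by the $v_j$ and $r$ further elements, and it is Noetherian by Theorem \ref{thm:fg}. But the ideals $I_n$ increase strictly, since the sequence is regular and $R_*/I_\infty\neq 0$. This is a contradiction.
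\end{proof}

\subsection{Partial structures}
Recall from \cite[\S I.3]{BMMS86} that an $H_\infty$--structure consists of maps $\xi_j\colon D_jR\to R$ for $j\geq 0$, with $\xi_1=\mathrm{id}$, subject to two conditions:
\begin{enumerate}
\item[(a)] the restriction of $\xi_{i+j}$ to $D_iR\wedge D_jR$ is the product of $\xi_i$ and $\xi_j$;
\item[(b)] the restriction of $\xi_{ij}$ to $D_iD_jR$ is $\xi_i\circ D_i\xi_j$.
\end{enumerate}
The product in (a) is the one defined by $\xi_2$. By an \emph{$H_\infty$--structure through arity $m$} we mean maps $\xi_j$ for $j\leq m$ satisfying all of these conditions that involve only such maps.

\begin{thm}\label{thm:arity}
Let $m\geq 2$. Then $\BP$ has an $H_\infty$--structure through arity $m$ if and only if $m<p^2$.
\end{thm}
\begin{proof}
The ring structure and properties (P1)--(P4) involve only arities up to $p^2$. The largest that occur are $2p$, for multiplicativity, and $p^2$, for (P4). So the proof of Theorem \ref{thm:bp} applies whenever $m\geq p^2$.

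For the converse, let $s\colon\BP\to\MU_{(p)}$ and $r\colon\MU_{(p)}\to\BP$ be Quillen's ring maps, so that $rs=\mathrm{id}$. Let $\xi'_j$ be the structure maps of $\MU_{(p)}$, and put
\[ g_j=\xi'_j\circ D_js,\qquad \xi_j=r\circ g_j. \]
Then $\xi_2$ induces the usual product, and (a) holds because $r$ is a ring map. Condition (b) reads
\[ r\circ\xi'_i\circ D_i(g_j)=r\circ\xi'_i\circ D_i(srg_j). \]

If $ij<p^2$, then $i<p$ or $j<p$. For $Z$ a $p$--local spectrum and $n<p$, the map $Z^{\wedge n}\to D_nZ$ is a split epimorphism. If $j<p$, this and the multiplicativity of $s$ give $g_j=srg_j$. If $i<p\leq j$, we may instead restrict both sides to $(D_j\BP)^{\wedge i}$, where each becomes the $i$--fold product of $rg_j$.
\end{proof}

\subsection{The earlier obstructions}
Theorem \ref{thm:bp} gives a proof that $\BP$ is not $\Einf$ which uses no secondary operations. Its computational ingredients are nevertheless close to those of Lawson and Senger, and were suggested by them.

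For $p=q=2$ the composite in Proposition \ref{prop:relation} is $Q^{20}Q^8$ in the usual upper indexing. This is the leading term of the relation behind the secondary operation of \cite{Law18}. The case $q=1$ of Proposition \ref{prop:mu} sends a generator of weight $2(p-1)$ to $v_3$. It corresponds to the calculation in $\MU$ used in \cite{Law18,Sen17}, which builds on \cite{JoN10}. Lawson \cite{Law17} has also studied the obstruction groups for an $\Einf$--structure on $\BP$ in terms of Dyer--Lashof operations.

What is different here is that the Adem relation is evaluated on a class in $\pi_*(\MU\wedge R)$. There its failure is visible to primary operations.

\section{Isogenies and the two calculations}\label{sec:calculations}
Both calculations rest on (P3), which says that modulo $\langle p\rangle(\alpha)$ the operation $P$ defines an isogeny of formal group laws \cite{Qui71,And95}. Both also use one formula for power sums.

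In $\fp[t,\tau]$ put $X=\prod_{a\in\fp}(t+a\tau)=t^p-\tau^{p-1}t$. The logarithmic derivative in $w$ of $w^p-\tau^{p-1}w-X$ is
\[ \sum_{a\in\fp}\frac{1}{w-(t+a\tau)}=-\sum_{n\geq 0}\frac{\tau^{p-1}X^n}{(w^p-\tau^{p-1}w)^{n+1}}. \]
Expanding in powers of $1/w$ gives
\begin{equation}\label{eq:trace}
\sum_{a\in\fp}(t+a\tau)^m=-\sum_{\substack{n,s\geq 0\\ pn+(p-1)(s+1)=m}}\binom{n+s}{n}X^n\tau^{(p-1)(s+1)}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:kochman}]
Take $R=Hk$. Let $t$ and $\tau$ be the ordinary Euler classes on $\CP$ and $BC_p$. The $\MU$ Euler classes are then $b(t)$ and $\alpha=b(\tau)$. Here $\langle p\rangle(\alpha)=0$, so $P$ is additive.

Steenrod's total power of $t$ is $X$. It is formed with the ordinary Thom class of the regular representation of $C_p$, whereas $P(t)$ is formed with the $\MU$ Thom class. Hence $P(t)=UX$ for a unit $U\in S^0(BC_p)$. By (P1) its constant term is $1$, so $U\equiv 1$ modulo $\fm$.

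We apply $P$ to $b(t)$, treating the tail of the series as in \eqref{eq:tail}. By (P3),
\[ \prod_{a\in\fp}b(t+a\tau)=UX+\sum_{n\geq 1}P(b_n)(UX)^{n+1}. \]
Since $\alpha\equiv\tau$ modulo $\fm$, reduction modulo $\fm^2$ gives
\[ X+X\sum_{m\geq 1}b_m\sum_{a\in\fp}(t+a\tau)^m\equiv UX+\sum_{n,i\geq 1}Q_i(b_n)\,\tau^iX^{n+1}. \]
Now use \eqref{eq:trace} and compare the coefficients of $\tau^iX^{n+1}$ for $n\geq 1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mu}]
Write $W=p^3q=p^r$. We will specialize $P$ to an explicit isogeny over $\bZ/p^2$ and then compute its target.

\emph{Step 1: specialization.}
For $i\geq 1$ put $C_{p^i}(x,y)=((x+y)^{p^i}-x^{p^i}-y^{p^i})/p$. This is a symmetric $2$--cocycle, and $C_{p^i}\equiv C^{p^{i-1}}$ modulo $p$. Give $v$ weight $W-1$, and let
\[ \phi\colon\MU_*\to\bZ[v]/(pv,v^2) \]
be the graded map classifying the formal group law $x+y+vC_W(x,y)$. For this law
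\[ [i](\alpha)=i\alpha+\frac{i^W-i}{p}\,v\alpha^W,\qquad \langle p\rangle(\alpha)=p-v\alpha^{W-1}. \]
In particular $\phi(v_r)=-v$, so $\phi$ identifies $N_{W-1}(\MU)$ with $\fp v$.

The map $\phi$ takes homogeneous power series to polynomials. Following it by $\alpha\mapsto 1$ and $v\mapsto p$ kills $\langle p\rangle(\alpha)$ and defines a ring map
\[ \rho\colon\bigoplus_n\MU^{2n}(\CP\times\CP\times BC_p)\to\bZ/p^2[x,y]. \]
By (P1) and (P2), $\rho P$ is a ring map as well. If $a\in\MU_*$ has weight $n>0$, then $\rho P(a)=p\,\mu(a)$, where $\mu(a)\in\fp$ is given by
\[ \phi(Q_{W-1-pn}\,a)=\mu(a)v \]
for $pn<W-1$ and is zero otherwise. Since $W-1-p\,n(q)=l(q)$, it suffices to find an $a$ of weight $n(q)$ with $\mu(a)\neq 0$.

Under $\rho$ the law $F$ becomes the polynomial group law
\[ \bar F(x,y)=x+y+pC_W(x,y), \]
and $[i](\alpha)$ becomes $i^W$. So (P3) gives
\[ \rho P(x)=g(x):=\prod_{i=0}^{p-1}\bar F(x,i^W). \]
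Apply $\rho P$ to the Euler class $F(x,y)=x+y+\sum_{s,t\geq 1}a_{st}x^sy^t$. A sufficiently deep tail of this series is killed for reasons of weight. We obtain
\begin{equation}\label{eq:isogeny}
g(\bar F(x,y))=g(x)+g(y)+p\,c(g(x),g(y)),
\end{equation}
where $c(X,X')=\sum_{s,t}\mu(a_{st})X^sX'^t$. We must show that $c$ is nonzero in total degree $n(q)+1=(2p-1)q$.

\emph{Step 2: a logarithm for the target.}
The polynomial $\ell(x)=x^W-x$ over $\bZ/p^2$ satisfies $\ell(\bar F(x,y))=\ell(x)+\ell(y)$ and $\ell(1)=0$. So $\ell$ is invariant under $x\mapsto\bar F(x,1)$. So is $g$, whose factors are permuted by this substitution.

Put $Y=x^p-x$ and write $g=Y+pG$ with $G\in\fp[x]$. Raising $x^p=x+Y$ to the power $p^i$, for $i\geq 1$, gives
\[ x^{p^{i+1}}-x^{p^i}=Y^{p^i}+p\,C(x,Y)^{p^{i-1}}=g^{p^i}+p\,C(x,Y)^{p^{i-1}}. \]
Summing over $i$ we find
\[ \ell=\sum_{i=0}^{r-1}g^{p^i}+p(D-G),\qquad\text{where}\quad D(x)=\sum_{i=0}^{r-2}C(x,Y)^{p^i}\in\fp[x]. \]
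The invariance of $\ell$ and $g$ shows that $D-G$ is invariant under $x\mapsto x+1$. So $D-G=\Theta(Y)$ for a polynomial $\Theta$ over $\fp$, and $\ell=L(g)$ with
\[ L(X)=\sum_{i=0}^{r-1}X^{p^i}+p\,\Theta(X). \]

Now apply $L$ to \eqref{eq:isogeny}. The derivative of $L$ is $1$ modulo $p$. The substitution $(X,X')=(g(x),g(y))$ is injective modulo $p$, and hence injective over $\bZ/p^2$. Therefore
\[ p\,c(X,X')=L(X)+L(X')-L(X+X'). \]
For $d=(2p-1)q$, which is not a power of $p$, the polynomial $X^d+X'^d-(X+X')^d$ is nonzero modulo $p$. So it suffices to show that $\Theta$ has a nonzero coefficient in degree $(2p-1)q$.

\emph{Step 3: the coefficient.}
We work in $\fp[x]$. Define an $\fp[Y]$--linear map $\pi\colon\fp[x]\to\fp[Y]$ by
\[ \pi(f)=-\sum_{a\in\fp}f(x+a)\frac{Y}{x+a}. \]
We have $\pi(1)=1$, since $dY/dx=-1$. Expanding the product that defines $g$ gives
\[ G=G_1+\sum_{a\in\fp}\frac{Y}{x+a}\,C(x,a)^{p^{r-1}}, \]
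where $pG_1=\prod_i(x+i^W)-Y$, so that $G_1$ has degree less than $p$.

For $a\in\fp$ the cocycle identity for $C$ gives
\[ C(x,a)^p-C(x,a)=C(x+Y,a)-C(x,a)=C(x+a,Y)-C(x,Y). \]
Summing the $p^i$th powers of this identity for $0\leq i\leq r-2$ gives
\[ C(x,a)^{p^{r-1}}=C(x,a)+D(x+a)-D(x). \]
Hence $G=G_0-\pi(D)+D$, where
\[ G_0=G_1+\sum_{a\in\fp}\frac{Y}{x+a}\,C(x,a) \]
has degree at most $2p-2$ in $x$. Thus $\Theta(Y)=\pi(D)-G_0$. This shows that $G_0$ is a polynomial in $Y$, necessarily of degree at most one. So $\Theta$ and $\pi(D)$ have the same coefficients in degrees above one.

Finally,
\[ \pi(D)=\sum_{i=0}^{r-2}\ \sum_{u=1}^{p-1}\frac{1}{p}\binom{p}{u}\,Y^{(p-u)p^i}\,\pi(x^{up^i}). \]
By \eqref{eq:trace} with $\tau=1$, the polynomial $\pi(x^m)$ is zero for $0<m<p$. It is monic of degree $m/p$ in $Y$ when $m$ is a positive multiple of $p$. So the terms with $i=0$ vanish, and for $i\geq 1$ the term $(i,u)$ involves only powers $Y^d$ with
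\[ (p-u)p^i\leq d\leq(p-u)p^i+up^{i-1}<(p-u+1)p^i. \]
These ranges are pairwise disjoint. The range for $(i,u)=(r-2,p-1)$ ends at $pq+(p-1)q=(2p-1)q$, and the coefficient there is $\frac1p\binom{p}{p-1}=1$. This completes the proof.
\end{proof}

\begin{remark}
The smallest case can be checked by hand. For $p=2$ and $q=1$ we have $g=x^2+x+2x^5$, and in $\bZ/4[x]$
\[ x^8-x=g+g^2+g^4+2(g+g^3). \]
So $\Theta(X)=X+X^3$. The cubic term is the one that sends the generator of $N_2(\MU)$ to $v_3$.
\end{remark}

\end{document}
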